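\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,paralist,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{expl}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\sln}{\mathfrak{sl}_n}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\diag}{\operatorname{diag}}

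\title[Smooth components of moduli of flat connections]{Smooth components of the moduli space of flat connections on a closed 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask which smooth affine varieties over $\overline{\Q}$ occur as connected components, consisting of irreducible characters, of the $SL_n$-character scheme of a closed oriented 3-manifold. For $n\geq 3$ we prove that a curve or a surface occurs if and only if the square of its canonical bundle is trivial. The 3-manifold can then be taken to be a hyperbolic integral homology sphere. For $n=2$ the same holds for closed subvarieties of algebraic tori.

In arbitrary dimension, and with the same proviso for $n=2$, we show that a variety occurs as soon as its tangent bundle stably carries a nondegenerate quadratic form. Conversely, the tangent bundle of every variety that occurs has this property topologically.
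\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Moduli spaces of flat connections have been among the main tools of three-dimensional topology since the work of Culler and Shalen \cite{CS}. They underlie Chern-Simons invariants \cite{Wi}, $SL_2(\C)$ Floer homology \cite{AM} and skein modules \cite{GS}. A basic problem is to decide which algebraic varieties arise in this way. Kapovich and Millson \cite{KM} treated its local form and proved a universality theorem for the singularities. The global form is of a different nature. This is already visible for smooth components, which have no local invariant besides their dimension. Here we classify the smooth components of dimension at most two in every rank $n\geq 3$. In all dimensions, we find the exact restriction on their stable tangent bundles in topological $K$-theory. In contrast with the case of general finitely presented groups, not every smooth affine variety appears.

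\subsection{The character scheme and its regular components}

Fix $n\geq 2$ and let $k=\overline{\Q}\subset\C$. For a finitely generated group $\pi$, the character scheme is the affine $k$-scheme
\begin{equation}
\M_n(\pi)=\Spec\, \OO\big(\Hom(\pi,SL_n)\big)^{SL_n}.
\end{equation}
We do not pass to the reduced scheme. For a closed connected oriented 3-manifold $M$ we put $\M_n(M)=\M_n(\pi_1M)$. Nothing is lost by working over $k$, since the connected components over $\C$ are obtained from those over $k$ by extension of scalars.

We use two standard facts, see \cite{LM}, \cite{Si}:
\begin{itemize}
\item Irreducible characters form an open subscheme $\M_n^{\mathrm{irr}}(\pi)$. Over it, $\Hom(\pi,SL_n)$ is a principal $PGL_n$-bundle.
\item The Zariski tangent space at the character of an irreducible representation $\rho$ is $H^1(\pi;\sln)$, with $\pi$ acting by $\Ad\rho$.
\end{itemize}

\begin{defn}
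A \emph{regular component} of $\M_n(\pi)$ is a connected component which is smooth and contained in $\M_n^{\mathrm{irr}}(\pi)$. A variety \emph{occurs in rank $n$} if it is isomorphic to a regular component of $\M_n(M)$ for some closed connected oriented 3-manifold $M$.
\end{defn}

Varieties are connected and defined over $k$. A variety that occurs is smooth and affine. We write $T_X$ for the tangent bundle and $\omega_X$ for the canonical bundle. A variety is \emph{very affine} if it is a closed subvariety of an algebraic torus, i.e., if its coordinate ring is generated by units.

\subsubsection{Chern-Simons heuristics}
A regular component $X$ is a Morse-Bott critical manifold of the complex Chern-Simons functional. The Hessian is a nondegenerate quadratic form on its normal bundle. The tangent space to the space of all connections also has such a form, given by the Hodge star. This suggests that $T_X$ is a difference of two bundles with quadratic forms. Both have infinite rank, so this is no proof, but it explains the role of the following notions.

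\begin{defn}
An algebraic vector bundle is \emph{orthogonal} if it admits a nondegenerate symmetric bilinear form. It is \emph{stably orthogonal} if its sum with some trivial bundle is orthogonal. A topological complex vector bundle is \emph{stably real} if its sum with some trivial bundle is the complexification of a real bundle.
\end{defn}

Since $O(d,\C)$ retracts onto $O(d)$, ``stably real'' is the topological version of ``stably orthogonal.''

\subsection{Realization of smooth affine varieties -- main result 1}

\begin{thm}\footnote{This is Theorem \ref{thm: realization}.}\label{intro A}
Let $X$ be a smooth affine variety with stably orthogonal tangent bundle. Suppose that $n\geq 3$, or that $n=2$ and $X$ is very affine. Then $X$ is isomorphic to a regular component of $\M_n(M)$ for a hyperbolic integral homology sphere $M$.
\end{thm}

For $n\geq 3$ this applies, for instance, to every smooth complete intersection in affine space and to every connected affine algebraic group.

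\subsection{Restrictions on the tangent bundle -- main result 2}

\begin{thm}\footnote{See Propositions \ref{prop: K0} and \ref{prop: real}.}\label{intro B}
Let $n\geq 2$, let $M$ be a closed connected oriented 3-manifold, and let $X$ be a smooth connected open subscheme of $\M_n^{\mathrm{irr}}(M)$. Then:
\begin{enumerate}[(a)]
\item $[T_X]=[T_X^*]$ in $K_0(X)$. In particular, $\omega_X^{\otimes 2}$ is trivial.
\item The topological vector bundle $T_X$ on $X(\C)$ is stably real.
\end{enumerate}
\end{thm}

\subsection{Classification -- main result 3}

The sufficient and the necessary conditions meet in the following statements.

\begin{thm}\footnote{See Theorem \ref{thm: low dim} and Proposition \ref{prop: top}.}\label{intro C}
\begin{enumerate}[(a)]
\item Let $X$ be a smooth affine variety of dimension at most two, very affine if $n=2$. Then $X$ occurs in rank $n$ if and only if $\omega_X^{\otimes 2}$ is trivial.
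\item Let $n\geq 3$ and let $\xi$ be a complex vector bundle on a finite connected CW complex $Y$. Then $\xi$ is stably real if and only if there are a variety $X$ occurring in rank $n$ and a map $f\colon Y\to X(\C)$ with $[f^*T_X]=[\xi]$ in reduced $K$-theory.
\item Let $n\geq 3$. Every smooth quasi-projective variety is homotopy equivalent to a variety occurring in rank $n$.
\end{enumerate}
In all three cases the 3-manifold can be taken to be a hyperbolic integral homology sphere.
\end{thm}

\begin{rem}
Two points remain open. First, for $n=2$ our existence result covers only very affine varieties. Second, in dimension at least three we do not obtain a complete algebraic criterion. If $X$ occurs, then by Theorem \ref{intro B} the class of $T_X$ has order at most two in $K_0(X)$ modulo orthogonal bundles, and its topological counterpart vanishes. We do not know whether the class itself must vanish.
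\end{rem}

\subsection{Motivating example: once-punctured curves}

Let $C$ be a smooth projective curve of genus $g$, let $X=C\setminus\{p\}$, and let $n\geq 3$. By Theorem \ref{intro C}, $X$ occurs if and only if
\begin{equation}\label{eq: curve}
2K_C\sim (4g-4)\,p .
\end{equation}
This always holds for $g\leq 1$, and it holds if $p$ is a Weierstrass point of a hyperelliptic curve. On a given curve of genus $g\geq 2$ it holds for at most finitely many $p$, because $p\mapsto \OO((4g-4)p)$ is a finite map to the Picard variety.

On the other hand, \emph{every} $C\setminus\{p\}$ is a regular component for some finitely presented group (Remark \ref{rem: groups}). It is also covered by affine open subsets with trivial tangent bundle, and each of these occurs. Thus (\ref{eq: curve}) is a global condition, and it is imposed by the topology of 3-manifolds.

\subsection{Relation to earlier work and historical remarks}

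Kapovich and Millson \cite{KM} showed that germs of $SL_2$-representation schemes of closed 3-manifolds are essentially arbitrary germs of schemes over $\Q$. For oriented manifolds, the moduli space is $(-1)$-shifted symplectic \cite{PTVV}, and so its irreducible part is locally a critical locus \cite{BBJ}. Neither result says which smooth varieties are components. Positive-dimensional smooth components have been studied for special manifolds, notably Seifert fibered homology spheres \cite{FS}, \cite{BC}.

For finitely generated groups, Rapinchuk \cite{Ra} realized every affine variety over $\Q$ as a character variety with one point removed, using elementary matrices over rings. Section \ref{sec: groups} is a first-order version of that construction, which we prove directly.

Part (a) of Theorem \ref{intro B} is essentially known. The trivialization of $\omega_X^{\otimes2}$ is the adjoint Reidemeister torsion, and Naef and Safronov \cite{NS} treat it $K$-theoretically on the whole derived moduli stack. We include the short proof. To our knowledge, Theorems \ref{intro A}, \ref{intro B}(b) and \ref{intro C} are new.

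Our surgery construction uses Wall's method of realizing forms by regular homotopies \cite[Theorem 5.8]{Wa}. Twisted homology of 3-manifolds has been prescribed before for representations with finite image, by Cooper and Long \cite{CL} and by Sawin and Wood \cite{SW}. What we need in addition is to control it at all points of a noncompact variety at once. A generic choice does not achieve this, since a certain determinant has to be a unit and not merely nonzero. Hyperbolicity comes from a theorem of Auckly, Kim, Melvin and Ruberman \cite{AKMR}.

\section{Smooth affine varieties as components for finitely presented groups}\label{sec: groups}

In this section and the next two, $X$ is a smooth affine variety, very affine if $n=2$.

\subsection{Plan of the proof of Theorem \ref{intro A}}
\begin{enumerate}
\item We construct a finite 2-complex $Z$ such that $X$ is a regular component of $\M_n(\pi_1Z)$. Its second twisted homology is a vector bundle $P$, stably isomorphic to $T_X^*$ (Proposition \ref{prop: complex}).
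\item We thicken $Z$ to a 4-manifold $W$. The extra infinitesimal deformations that appear on $\partial W$ are measured by the radical of the intersection form on $P$ (Lemma \ref{lem: boundary}).
\item We change the thickening until this form is nondegenerate at every point of $X$ (Proposition \ref{prop: nondegenerate}). Only this step uses the hypothesis on $T_X$.
\item We replace $\partial W$ by a hyperbolic manifold with the same twisted homology.
\end{enumerate}

\subsection{The elementary group and its adjoint representation}

Choose a number field $K\subset k$ and a smooth $K$-algebra $R$ with $X=\Spec(R\otimes_Kk)$. A \emph{point} of $X$ is a $K$-algebra homomorphism $x\colon R\to k$. Every maximal ideal of $R$ is the kernel of a point. For an $R$-module $N$ we put $N_x=N\otimes_{R,x}k$. The module $\Omega=\Omega_{R/K}=\Omega_{R/\Q}$ is projective of rank $\dim X$. After enlarging $K$, we may assume that $\Omega$ is stably orthogonal if $T_X$ is, and that $R$ is generated by units if $n=2$.

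Fix a finitely generated subring $R_0\subset R$ with $\frac1{6n}\in R_0$ and $\Q\cdot R_0=R$. If $n=2$, we take it of the form $\Z[u_1^{\pm1},\ldots,u_s^{\pm1}]$ with $u_i\in R^\times$. Put
\begin{equation}
\Gamma=\big\langle e_{ij}(a)\;\big|\; i\neq j,\ a\in R_0\big\rangle\subset SL_n(R),\qquad V=\sln(R).
\end{equation}
Here:
\begin{itemize}
\item $e_{ij}(a)=1+aE_{ij}$, with $E_{ij}$ the matrix units.
\item $V$ carries the nondegenerate form $\langle v,v'\rangle=\tr(vv')$, and $\Gamma$ acts on it by conjugation.
\end{itemize}
We extend the action to a ring homomorphism $\Ad\colon\Z[\Gamma]\to\End_R(V)$, and write $I\subset\Z[\Gamma]$ for the augmentation ideal. By Whitehead's lemma, $\Gamma$ contains all diagonal matrices in $SL_n(R_0)$.

\begin{lem}\label{lem: perfect}
The group $\Gamma$ is finitely generated and perfect.
\end{lem}
\begin{proof}
For $n\geq3$ both claims follow from
\begin{equation}\label{eq: Steinberg}
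[e_{ij}(a),e_{jl}(b)]=e_{il}(ab)\qquad (i,j,l\text{ distinct}).
\end{equation}
For $n=2$, conjugation by $\diag(u,u^{-1})$ multiplies the argument of $e_{12}$ by $u^2$ and that of $e_{21}$ by $u^{-2}$. Hence $\Gamma$ is generated by the matrices $\diag(u_i,u_i^{-1})$, $e_{12}(u^\alpha)$ and $e_{21}(u^\alpha)$, where $\alpha\in\{0,1\}^s$. It is perfect because $e_{12}(a)=[\diag(2,\frac12),e_{12}(a/3)]$, and similarly for $e_{21}$.
\end{proof}

\begin{lem}\label{lem: span}
\begin{enumerate}[(a)]
\item There is $\theta\in I$ with $\Ad(\theta)=\mathrm{id}_V$.
\item Every element of $\End_R(V)$ has a positive integer multiple in $\Ad(I)$.
\end{enumerate}
\end{lem}
\begin{proof}
For $i\neq j$ we have $\Ad e_{ij}(a)=\exp(a\ad E_{ij})$ and $(\ad E_{ij})^3=0$. Therefore
$$a\ad E_{ij}=\Ad e_{ij}(a/2)-\Ad e_{ij}(-a/2)\in \Ad(I)\qquad\text{for } a\in R_0.$$
So $\Ad(I)$ contains all $R_0$-linear combinations of nonempty products of the operators $\ad E_{ij}$, $i\neq j$. Among them are
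$$\ad E_{ii}=\frac1n\sum_{j\neq i}[\ad E_{ij},\ad E_{ji}]\qquad\text{and}\qquad \mathrm{id}_V=\frac1{2n}\sum_{i,j}\ad E_{ij}\,\ad E_{ji}.$$
This proves (a). The adjoint representation of $\sln(\Q)$ is absolutely irreducible. By Burnside's theorem the products above span $\End_\Q(\sln(\Q))$ over $\Q$. Since $\Q\cdot R_0=R$, we get (b).
\end{proof}

\subsection{First-order deformations}

A point $x$ gives a representation $\rho_x\colon\Gamma\to SL_n(k)$. It is irreducible, since its image contains $SL_n(\Z)$. We also note that
\begin{equation}\label{eq: trace}
\tr\big(e_{12}(a)e_{21}(1)\big)=n+a.
\end{equation}

\begin{lem}\label{lem: H1}
For every point $x$, the map $T_xX\to H^1(\Gamma;V_x)$ sending a derivation $\delta$ to the class of the cocycle $\gamma\mapsto\delta(\gamma)\rho_x(\gamma)^{-1}$ is an isomorphism.
\end{lem}
\begin{proof}
Let $\epsilon^2=0$. Elements of $T_xX$ are ring homomorphisms $\varphi\colon R_0\to k[\epsilon]$ lifting $x$. Elements of $H^1(\Gamma;V_x)$ are homomorphisms $\rho\colon\Gamma\to SL_n(k[\epsilon])$ lifting $\rho_x$, up to conjugation by matrices congruent to $1$ modulo $\epsilon$. Our map applies $\varphi$ to the matrix entries. It is injective by (\ref{eq: trace}).

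To prove surjectivity, take any $\rho$. Choose integers $m_i$ with sum zero such that the differences $m_i-m_j$, $i\neq j$, are nonzero and pairwise distinct. Let $t=\diag(2^{m_1},\ldots,2^{m_n})\in\Gamma$. Its eigenvalues are distinct, so after a conjugation $\rho(t)$ is diagonal.

The matrix $\rho(e_{ij}(a))$ is unipotent, because it is so modulo $\epsilon$. Its logarithm $\ell(a)$ is additive in $a$. From $te_{ij}(a)t^{-1}=e_{ij}(2^{m_i-m_j}a)$ we obtain
$$\rho(t)\,\ell(a)\,\rho(t)^{-1}=2^{m_i-m_j}\ell(a).$$
Conjugation by $\rho(t)$ multiplies the entry in position $(p,q)$ by a scalar congruent to $2^{m_p-m_q}$. Hence all entries of $\ell(a)$ outside position $(i,j)$ vanish. Thus
$$\rho(e_{ij}(a))=e_{ij}(\varphi_{ij}(a)),$$
where $\varphi_{ij}\colon R_0\to k[\epsilon]$ is additive and lifts $x$. It remains to show that, after a diagonal conjugation, all $\varphi_{ij}$ are equal to one ring homomorphism.

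\textbf{Case $n\geq3$.} By (\ref{eq: Steinberg}), $\varphi_{il}(ab)=\varphi_{ij}(a)\varphi_{jl}(b)$ for distinct $i,j,l$. The units $c_{ij}=\varphi_{ij}(1)$ therefore satisfy $c_{il}=c_{ij}c_{jl}$, and consequently $c_{ij}c_{ji}=1$. Setting $c_{11}=1$, we get $c_{ij}=c_{i1}/c_{j1}$. So a diagonal conjugation makes all $c_{ij}$ equal to $1$. Taking $a=1$ or $b=1$ now shows that all $\varphi_{ij}$ coincide. Their common value is multiplicative.

\textbf{Case $n=2$.} After a diagonal conjugation, $\varphi_{12}(1)=1$. For a unit $u$ of $R_0$ put
$$w(u)=e_{12}(u)e_{21}(-u^{-1})e_{12}(u)=\begin{pmatrix}0&u\\-u^{-1}&0\end{pmatrix}.$$
The relation $w(u)t=t^{-1}w(u)$ forces the upper left entry of $\rho(w(u))$ to vanish. This entry is $1-\varphi_{12}(u)\varphi_{21}(u^{-1})$. Hence $\varphi_{21}(u^{-1})=\varphi_{12}(u)^{-1}$ and $\rho(w(u))=w(\varphi_{12}(u))$. Since $w(u)w(1)^{-1}=\diag(u,u^{-1})$ is multiplicative in $u$, the map $\varphi_{12}$ is multiplicative on units. It then agrees with $\varphi_{21}$ on units. Units generate $R_0$ as an abelian group, so $\varphi_{12}=\varphi_{21}$ is a ring homomorphism.
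\end{proof}

\subsection{Passing to a finite presentation}

\begin{prop}\label{prop: complex}
There are a finite 2-complex $Z$ with one vertex and a surjection $\pi_1Z\to\Gamma$ with the following properties.
\begin{enumerate}[(a)]
\item $H_1(Z;\Z)=0$.
\item $\dim H_1(Z;V_x)=\dim X$ for every point $x$.
\item $P=H_2(Z;V)$ is a direct summand of $C_2(Z;V)$, and $P_x=H_2(Z;V_x)$ for every point $x$.
\item $P$ is stably isomorphic to $\Omega$. If $T_X$ is stably orthogonal, then $P$ is orthogonal.
\end{enumerate}
\end{prop}
\begin{proof}
Take a presentation of $\Gamma$ with finitely many generators and possibly infinitely many relators. In its presentation complex, the 1-boundaries with coefficients in $V$ form a submodule of a finitely generated $R$-module. They therefore come from finitely many 2-cells. The same holds with coefficients in $\Z$. Let $Z$ consist of the 1-skeleton and all these cells. Then $H_1(Z;-)=H_1(\Gamma;-)$ for the coefficients $\Z$, $V$ and $V_x$. Lemma \ref{lem: perfect} gives (a). Since $V_x$ is self-dual, Lemma \ref{lem: H1} gives (b).

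Write $C_i=C_i(Z;V)$. On $H_0(Z;V)$ the element $\theta$ acts both as the identity and as zero. So $H_0(Z;V)=0$ and $C_1\to C_0$ is split surjective. Its kernel $N$ is stably free. Both $N$ and $H_1(Z;V)=\operatorname{coker}(C_2\to N)$ commute with specialization to points.

Pairing with the cocycle $\gamma\mapsto d\gamma\,\gamma^{-1}\in V\otimes_R\Omega$ gives a map $H_1(Z;V)\to\Omega$. At each point it is the transpose of the isomorphism of Lemma \ref{lem: H1}. By Nakayama's lemma it is surjective. It splits because $\Omega$ is projective, so its kernel has zero fibers and vanishes. We obtain an exact sequence
$$0\to P\to C_2\to N\to\Omega\to0.$$
This sequence is split, as $\Omega$ and $N$ are projective. This proves (c) and the first claim in (d).

Wedging $Z$ with a 2-sphere adds the free module $V$ to $P$ and preserves (a)--(c). If $\Omega$ is stably orthogonal, doing this sufficiently often makes $P$ orthogonal.
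\end{proof}

\subsection{A criterion for being a component}

\begin{lem}\label{lem: criterion}
Let $\pi$ be a finitely generated group with a surjection onto $\Gamma$. Suppose that $\dim H_1(\pi;V_x)=\dim X$ for every point $x$. Then $x\mapsto[\rho_x]$ is an isomorphism from $X$ onto a regular component of $\M_n(\pi)$.
\end{lem}
\begin{proof}
By (\ref{eq: trace}), traces generate $\OO(X)$. Hence $X\to\M_n(\pi)$ is a closed embedding. Its image consists of irreducible characters. The local ring of $\M_n(\pi)$ at $x$ surjects onto $\OO_{X,x}$, so its Krull dimension is at least $\dim X$. Its embedding dimension is $\dim H^1(\pi;V_x)=\dim X$. It is therefore regular, and in particular a domain, of dimension $\dim X$. A proper quotient would have smaller dimension, so the surjection is an isomorphism. Thus $X$ is also an open subscheme.
\end{proof}

\begin{rem}\label{rem: groups}
The lemma applies to $\pi=\pi_1Z$. So for finitely presented groups there is no condition on the tangent bundle.
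\end{rem}

\section{Thickenings and their intersection forms}

\subsection{The boundary of a thickening}

Let $Z$ be a presentation complex with $r$ generators and $m$ relators, and with $H_1(Z;\Z)=0$. Let $W_0$ be the boundary connected sum of $r$ copies of $S^1\times D^3$. Choose a framed link $\gamma_1,\ldots,\gamma_m$ in $\partial W_0$ whose components are joined to the base point by arcs and represent the relators. Attaching 2-handles along it gives an oriented 4-manifold $W\simeq Z$, which we call a \emph{thickening} of $Z$. Its handle chain complex is the cellular chain complex of $Z$.

Let $\VV$ be a module over a commutative ring, equipped with a symmetric bilinear form $\langle\,,\rangle$ and an action of $\pi_1Z$ preserving it. The cases we need are $\VV=\Z$, $V$ and $V_x$. A thickening defines a symmetric intersection form $\lambda_W$ on
$$H_2(W;\VV)=H_2(Z;\VV)\subset C_2(Z;\VV)=\VV^m.$$
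It is compatible with change of coefficients. We denote the orthogonal sum form on $\VV^m$ by $\langle\,,\rangle$ as well.

\begin{lem}\label{lem: boundary}
Let $M=\partial W$. Then $\pi_1M\to\pi_1Z$ is surjective. For $\VV=\Z$ or $V_x$ there is an exact sequence
$$H_2(Z;\VV)\xrightarrow{\lambda_W}H_2(Z;\VV)^*\to H_1(M;\VV)\to H_1(Z;\VV)\to0.$$
\end{lem}
\begin{proof}
Turned upside down, $W$ is built from $M\times[0,1]$ with handles of index at least two. This gives the first claim and $H_1(W,M;\VV)=0$. By Lefschetz duality and universal coefficients, $H_2(W,M;\VV)=H^2(W;\VV)=H_2(W;\VV)^*$. For $\VV=\Z$ this uses $H_1(Z;\Z)=0$. The sequence is now that of the pair $(W,M)$.
\end{proof}

\subsection{Changing the thickening}

\begin{lem}\label{lem: Wall}
Let $W$ be a thickening of $Z$, let $B$ be an $m\times m$ matrix over $\Z[\pi_1Z]$, and let $f_1,\ldots,f_m\in\Z$. There is a thickening $W'$ of $Z$ such that
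\begin{equation}\label{eq: Wall}
\lambda_{W'}(v,v')=\lambda_W(v,v')+\langle v,Bv'\rangle+\langle Bv,v'\rangle+\sum_if_i\langle v_i,v_i'\rangle
\end{equation}
for every $\VV$ and all $v,v'\in H_2(Z;\VV)$.
\end{lem}

This is Wall's construction. We spell it out in Appendix \ref{app: Wall}, because the classes $v,v'$ need not be spherical.

\subsection{Making the form nondegenerate at every point}

\begin{prop}\label{prop: nondegenerate}
Suppose that $T_X$ is stably orthogonal. Then there is an integral homology sphere $M$ with a surjection $\pi_1M\to\Gamma$ such that $\dim H_1(M;V_x)=\dim X$ for every point $x$.
\end{prop}

\begin{proof}
Take $Z$ and $P\subset V^m$ from Proposition \ref{prop: complex}, and let $q$ be a nondegenerate symmetric form on $P$. We lift elements of $I$ to the augmentation ideal of $\Z[\pi_1Z]$ without changing notation.

\textbf{Step 1.} (The integral form.) The subgroup $H_2(Z;\Z)\subset\Z^m$ is a direct summand, so any symmetric form on it extends to $\Z^m$. Any symmetric integer matrix can be written as $B+B^T+\diag(f_i)$. By Lemma \ref{lem: Wall}, there is thus a thickening $W$ of $Z$ whose integral intersection form is unimodular. Let $\lambda$ be its intersection form on $P$.

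\textbf{Step 2.} (The correction term.) Since $P$ is a direct summand, $q-\lambda$ extends to a symmetric form on $V^m$. Hence there is a self-adjoint $S\in\End_R(V^m)$ with
\begin{equation}\label{eq: S}
\lambda(u,u')+\langle Su,u'\rangle=q(u,u')\qquad\text{for }u,u'\in P.
\end{equation}
We cannot add $S$ to $\lambda$ directly, since it need not come from the integral group ring. However, Lemma \ref{lem: span}(b) gives an integer $N\geq1$ and an $m\times m$ matrix $\widetilde S$ over $I$ with
$$\Ad(\widetilde S)=\tfrac12N^2S.$$
We will divide by $N$ using auxiliary handles. Put $\nu=1+(N-1)\theta$. This element acts as $1$ on $\Z$ and as $N$ on $V$.

\textbf{Step 3.} (Auxiliary handles.) Let $Z'$ be the wedge of $Z$ with $2m$ two-spheres. Thicken it by attaching handles to $W$ along a split $0$-framed unlink. Then
$$H_2(Z';\VV)=H_2(Z;\VV)\oplus\VV^m\oplus\VV^m,$$
with intersection form $\lambda_W\oplus0\oplus0$. Write elements as $(u,y,z)$. Apply Lemma \ref{lem: Wall} with all $f_i=0$ and
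$$B(u,y,z)=(0,\ \nu z-\theta u,\ \widetilde Sz).$$
Call the resulting thickening $W'$, and put $M=\partial W'$.

With coefficients in $\Z$, both $\theta$ and $\widetilde S$ act as zero. The new form is
$$\lambda_W(u,u')+\langle y,z'\rangle+\langle z,y'\rangle,$$
which is unimodular. By Lemma \ref{lem: boundary}, $M$ is an integral homology sphere and $\pi_1M$ surjects onto $\Gamma$.

With coefficients in $V_x$, the new form on $P_x\oplus V_x^m\oplus V_x^m$ is
$$\lambda(u,u')+\langle y,Nz'-u'\rangle+\langle Nz-u,y'\rangle+N^2\langle Sz,z'\rangle.$$
Let $(u,y,z)$ lie in its radical. Testing against $y'$ gives $u=Nz$. Testing against $z'$ gives $y=-NSz=-Su$. Testing against $u'\in P_x$ and using (\ref{eq: S}) gives
$$0=\lambda(u,u')-\langle y,u'\rangle=q(u,u').$$
Hence $u=0$, and then $y=z=0$. The form is therefore nondegenerate for every $x$. By Lemma \ref{lem: boundary}, $H_1(M;V_x)\cong H_1(Z';V_x)=H_1(Z;V_x)$, which has dimension $\dim X$.
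\end{proof}

\section{The realization theorem}

We use the following result of Auckly, Kim, Melvin and Ruberman \cite{AKMR}.\footnote{It is their main theorem with twisted coefficients, for the trivial group action. They construct an invertible $\Z[\pi_1M]$-homology cobordism from $M$ to $M'$. It embeds in $M\times[0,1]$, and projection to $M$ gives the map. See also Kawauchi's imitation theory \cite{Ka}.}

\begin{thm}\label{thm: AKMR}
For every closed connected oriented 3-manifold $M$ there are a closed oriented hyperbolic 3-manifold $M'$ and a degree one map $M'\to M$ inducing an isomorphism on homology with coefficients in $\Z[\pi_1M]$.
\end{thm}

\begin{thm}\label{thm: realization}
Let $X$ be a smooth affine variety, very affine if $n=2$. If $T_X$ is stably orthogonal, then $X$ is a regular component of $\M_n(M')$ for a hyperbolic integral homology sphere $M'$.
\end{thm}
\begin{proof}
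Take $M$ from Proposition \ref{prop: nondegenerate} and $M'\to M$ from Theorem \ref{thm: AKMR}. A map of degree one is surjective on fundamental groups, so $\pi_1M'$ surjects onto $\Gamma$. A quasi-isomorphism of bounded complexes of free $\Z[\pi_1M]$-modules is a homotopy equivalence. Hence $M'\to M$ induces isomorphisms on homology with coefficients in $\Z$ and in every $V_x$. So $M'$ is an integral homology sphere, and Lemma \ref{lem: criterion} applies to $\pi_1M'$.
\end{proof}

\section{The tangent bundle of the smooth irreducible locus}

In this section $n\geq2$, $M$ is any closed connected oriented 3-manifold, and $X\subset\M_n^{\mathrm{irr}}(M)$ is a smooth connected open subscheme. Let $\g$ be the vector bundle on $X$ with fiber $\sln$ associated with the principal $PGL_n$-bundle of representations. It carries the trace form and a fiberwise action of $\pi_1M$ preserving that form.

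\subsection{The algebraic restriction}

\begin{prop}\label{prop: K0}
One has $[T_X]=[T_X^*]$ in $K_0(X)$, and $\omega_X^{\otimes2}$ is trivial.
\end{prop}
\begin{proof}
Triangulate $M$, with $c_i$ simplices of dimension $i$. Twisted cochains form a complex of vector bundles $C^i=\g^{\oplus c_i}$ on $X$. At each point, $H^0=0$ by irreducibility and $\dim H^1=\dim X$. By Poincar\'e duality, $H^3=0$ and $\dim H^2=\dim X$. So the differentials have constant rank. Since $X$ is reduced, the cohomology sheaves $\mathcal H^i$ are vector bundles with these fibers.

The tangent bundle of the space of representations over $X$ consists of the 1-cocycles, and its vertical part consists of the coboundaries. Thus $\mathcal H^1=T_X$. The cup product identifies $\mathcal H^2$ with $T_X^*$. Therefore
$$[T_X^*]-[T_X]=\sum_i(-1)^i[C^i]=\chi(M)\,[\g]=0.$$
Taking determinants gives the second claim.
\end{proof}

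\subsection{A symmetric operator built from two connections}

Consider the smooth complex vector bundle $E=\widetilde M\times_{\pi_1M}\g$ on $M\times X(\C)$. Its restriction $E_x$ to $M\times\{x\}$ has a flat connection $A=A_x$, which preserves the form $\langle\,,\rangle$ and depends smoothly on $x$.

Reducing the structure group to the compact orthogonal group, write $E=E_\R\otimes\C$ with $\langle\,,\rangle$ positive definite on $E_\R$. In general $A$ does not preserve $E_\R$. Let $\bar A$ be its complex conjugate, which is another flat connection preserving the form.

Fix a Riemannian metric on $M$, and let $H_x$ be the $L^2$ completion of $\Omega^0(M,E_x)\oplus\Omega^1(M,E_x)$. It has the symmetric bilinear form $(u,v)=\int_M\langle u\wedge *v\rangle$, for which the two summands are orthogonal, and the Hermitian product $(u,\bar v)$. We write ${}^T$ for the transpose with respect to the former and ${}^*$ for the adjoint with respect to the latter. Thus
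\begin{equation}\label{eq: adjoints}
d_A^*=d_{\bar A}^T,\qquad d_{\bar A}^*=d_A^T.
\end{equation}
Define
\begin{equation}
L_x(\phi,a)=\big(d_{\bar A}^T\,a,\ d_{\bar A}\phi+*d_Aa\big).
\end{equation}
The term $*d_A$ is the Hessian of the Chern-Simons functional at $A$, while the gauge-fixing terms use $\bar A$.\footnote{Hodge theory with one flat connection in the kinetic operator and another in the gauge-fixing operator appears in \cite[Section 2.5]{MW}, for two nearby unitary connections. Here the two connections need not be close.}

\begin{lem}\label{lem: L}
The operator $L_x$ is symmetric for the bilinear form, and its kernel is $H^1(M;E_x)=T_xX$.
\end{lem}
\begin{proof}
The gauge-fixing terms are transposes of each other. The form $(*d_Aa,a')=\int_M\langle d_Aa\wedge a'\rangle$ is symmetric by Stokes' theorem.

Let $L_x(\phi,a)=0$. Flatness of $A$ gives $d_A^T*d_A=0$. Applying $d_A^T$ to the second component and using (\ref{eq: adjoints}), we get $d_{\bar A}^*d_{\bar A}\phi=0$. Hence $d_A\bar\phi=0$, and $\phi=0$ by irreducibility. The remaining equations are $d_Aa=0$ and $d_A^*a=0$. The Hodge theorem for the Hermitian metric identifies their solutions with $H^1(M;E_x)$.
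\end{proof}

\subsection{The topological restriction}

We need the following finite-dimensional reduction, proved in Appendix \ref{app: reduction}.

\begin{lem}\label{lem: reduction}
Let $H$ be the complexification of a real Hilbert bundle over a compact metrizable space $Y$. Let $F$ be a norm-continuous family of compact operators on $H$ with $F^T=F$, such that $\ker(1-F)$ has constant dimension. Then the vector bundle $\ker(1-F)$ is stably real.
\end{lem}

\begin{prop}\label{prop: real}
The bundle $T_X$ on $X(\C)$ is stably real.
\end{prop}
\begin{proof}
The semialgebraic set $X(\C)$ has a compact deformation retract $Y$, so it suffices to work over $Y$.

Replace both $A$ and $\bar A$ in $L_x$ by the real orthogonal connection $\frac12(A+\bar A)$. The result is a twisted odd signature operator, which is elliptic and self-adjoint. It differs from $L_x$ by a bundle endomorphism, whose norm is bounded on $Y$ by a constant $c$. Hence $L_x+it$ is invertible for real $t>c$.

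The operators $F_x=it(L_x+it)^{-1}$ are compact by ellipticity and symmetric by Lemma \ref{lem: L}. They are norm-continuous in $x$: locally on $Y$ we can identify the bundles $E_{\R,x}$ isometrically, and then only the zeroth order part of $L_x$ varies. Finally, $\ker(1-F_x)=\ker L_x$. By Lemma \ref{lem: L}, taking cohomology classes identifies this kernel bundle with $T_X|_Y$. Lemma \ref{lem: reduction} finishes the proof.
\end{proof}

\section{Classification}

\subsection{Curves and surfaces}

\begin{thm}\label{thm: low dim}
Let $X$ be a smooth affine variety of dimension at most two, very affine if $n=2$. The following are equivalent:
\begin{enumerate}[(i)]
\item $X$ occurs in rank $n$.
\item $\omega_X^{\otimes2}$ is trivial.
\item $X$ is a regular component of $\M_n(M)$ for a hyperbolic integral homology sphere $M$.
\end{enumerate}
\end{thm}
\begin{proof}
Clearly (iii) implies (i), and (i) implies (ii) by Proposition \ref{prop: K0}. Assume (ii), so that $\omega_X$ is orthogonal. By Theorem \ref{thm: realization} it suffices to show that $T_X$ is stably orthogonal. The class
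$$y=[T_X]-[\omega_X]-(\dim X-1)[\OO_X]\in K_0(X)$$
has rank zero and trivial determinant. If $\dim X\leq1$, this means $y=0$. If $\dim X=2$, it means that $y$ lies in the subgroup $F^2$ generated by the classes $[\OO_x]$ of closed points \cite[Example 15.3.6]{Fu}.

On a surface, duality acts trivially on $F^2$, because the derived dual of $\OO_x$ is $\OO_x[-2]$. We claim that $F^2$ is divisible by two. A point $x$ lies on an integral closed curve in $X$. Let $C$ be its normalization and $x'\in C$ a point over $x$. Since $C$ is affine, $\Pic(C)$ is a quotient of the group of $k$-points of a Jacobian, and so is divisible. Thus $x'$ is linearly equivalent to $2D$ for some divisor $D$. Pushing forward along the finite map $C\to X$ gives $[\OO_x]\in2F^2$.

In all cases, then, $y=z+z^*$ for some $z\in K_0(X)$. As $X$ is affine, we can write $z=[Q]-b[\OO_X]$ with $Q$ a vector bundle, and equality in $K_0(X)$ implies stable isomorphism. So $T_X$ is stably isomorphic to the orthogonal bundle $\omega_X\oplus Q\oplus Q^*$.
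\end{proof}

\subsection{Tangent bundles and homotopy types in arbitrary dimension}

\begin{prop}\label{prop: top}
Parts (b) and (c) of Theorem \ref{intro C} hold, with hyperbolic integral homology spheres.
\end{prop}
\begin{proof}
Let $U$ be a smooth closed subvariety of an affine space, with normal bundle $\mathcal N$, and let $Q$ be an orthogonal bundle on $U$. Let $X$ be the total space of $\mathcal N\oplus Q$. Exact sequences of vector bundles split on affine varieties. Hence $T_X$ is the sum of a trivial bundle and the pullback of $Q$, and Theorem \ref{thm: realization} applies to $X$.

For (c), recall that every smooth quasi-projective variety is the base of an affine-space bundle with affine total space $U$ \cite{Jo}. Take this $U$ and $Q=0$.

For (b), one implication is Proposition \ref{prop: real}. For the other, we may assume $\xi=\eta\otimes\C$, where $\eta$ is classified by a map from $Y$ to the Grassmannian of $r$-planes in $\R^N$. Let $U$ be the variety of symmetric idempotent $N\times N$ matrices of trace $r$. It is closed and is a single $SO_N$-orbit, so it is smooth and connected. The images of the idempotents form an orthogonal bundle $Q$. The real matrices in $U(\C)$ form the real Grassmannian, on which $Q$ is the complexified tautological bundle. Let $f$ be the classifying map followed by the zero section $U\to X$. Then $f^*T_X$ is the sum of $\xi$ and a trivial bundle.
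\end{proof}

\subsection{Triviality of the canonical bundle is neither necessary nor sufficient}

\begin{expl}
Let $C$ be an elliptic curve with its origin removed, and let $L\in\Pic(C)$ have order two. The total space $X$ of $L$ is a smooth affine surface. Its canonical bundle is the pullback of $L^{-1}$, which has order two in $\Pic(X)=\Pic(C)$. So $X$ occurs in every rank $n\geq3$, although it has no nowhere vanishing algebraic volume form. In particular, the adjoint Reidemeister torsion need not have an algebraic square root on a regular component.
\end{expl}

\begin{expl}
Let $U=Sp_4/(Sp_2\times Sp_2)$. This is a smooth affine quadric of dimension four, homotopy equivalent to $\mathbb{HP}^1=S^4$, and $T_U$ is stably trivial. Let $X$ be the total space of the tautological rank two bundle $Q$ on $U$. Since $Q$ is symplectic, $\omega_X$ is trivial and $[T_X]=[T_X^*]$.

However, $c_2(T_X)=c_2(Q)$ generates $H^4(S^4;\Z)$. For a real bundle $\eta$ on $S^4$ one has $c_2(\eta\otimes\C)\equiv w_2(\eta)^2=0$ modulo $2$. So $T_X$ is not stably real, and this six-dimensional variety occurs in no rank. Thus part (b) of Theorem \ref{intro B} does not follow from part (a).
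\end{expl}

\appendix

\section{Two technical proofs}

\subsection{Proof of Lemma \ref{lem: Wall}: crossing changes}\label{app: Wall}

Each $\gamma_i$ is trivial in $\pi_1Z$. So a vector $v_i\in\VV$, transported along the base arc, extends to a parallel section along $\gamma_i$. This gives a twisted 1-cycle $\gamma(v)=\sum_i\gamma_i\otimes v_i$ in $\partial W_0$. Let $\gamma^+(v)$ be its push-off along the framing.

The inclusion $\partial W_0\subset W_0$ is an isomorphism on fundamental groups, and hence on first homology with any coefficients. Therefore $v\in H_2(Z;\VV)$ if and only if $\gamma(v)$ bounds a twisted 2-chain $c(v)$ in $\partial W_0$.

Represent $v$ by the cores of the handles, capped off with $c(v)$. Represent $v'$ by parallel copies of the cores, continued through a collar and capped off in the interior of $W_0$. These two cycles meet only where $c(v)$ meets $\gamma^+(v')$. With the appropriate orientation of $\partial W_0$, the intersection form is thus the twisted linking number
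$$\lambda_W(v,v')=c(v)\cdot\gamma^+(v').$$

Now move the framed link by a regular homotopy that fixes the base arcs. The traces of $\gamma(v)$ and $\gamma^+(v')$ are 2-chains in $\partial W_0\times[0,1]$. Capped off at both ends, they become cycles in $\partial W_0\times\R$, where all intersection numbers of 2-cycles vanish. So, up to an overall sign, the linking number changes by the intersection number of the two traces.

Given $i,j$ and $h\in\pi_1Z$, push a finger of $\gamma_i$ along an arc and through $\gamma_j$. We allow $i=j$. Choose the homotopy class of the arc so that, at the crossing, the two strands carry the vectors $v_i$ and $hv_j$. The traces then meet in exactly two points, which contribute
$$\pm\big(\langle v_i,hv_j'\rangle+\langle hv_j,v_i'\rangle\big).$$
Either sign can be achieved, by giving the finger a half twist. The new link represents the same relators. This proves (\ref{eq: Wall}) when $B$ has the single nonzero entry $B_{ij}=\pm h$. A full twist in the framing of $\gamma_i$ adds $\pm\langle v_i,v'_i\rangle$. The general case is a composition of these moves. \qed

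\subsection{Proof of Lemma \ref{lem: reduction}: reduction to a symmetric matrix}\label{app: reduction}

Since $F$ is compact and norm-continuous, every point of $Y$ has a neighborhood with a continuous family of real isometric embeddings $j_\alpha\colon\C^{N_\alpha}\to H$ such that $\|(1-j_\alpha j_\alpha^T)F\|<\frac13$. Choose a finite subcover and subordinate real functions $\chi_\alpha$ with $\sum\chi_\alpha^2=1$. Put
$$j=(\chi_\alpha j_\alpha)_\alpha\colon\C^N\to H,\qquad p=jj^T=\sum_\alpha\chi_\alpha^2\,j_\alpha j_\alpha^T.$$
Then $\|p\|\leq1$ and $\|(1-p)F\|<\frac13$. Transposing gives $\|F(1-p)\|<\frac13$. Hence $\|F-pFp\|<\frac23$, and the symmetric operator $G=1-F+pFp$ is invertible.

Define symmetric $N\times N$ matrices $\kappa=j^TFj$ and $\mu=j^TG^{-1}j$. Then $1-F=G-j\kappa j^T$. Consider the continuous family of symmetric matrices
$$\Sigma=\begin{pmatrix}\kappa&-1\\-1&\mu\end{pmatrix}.$$
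Its kernel consists of the pairs $(y,z)$ with $z=\kappa y$ and $y=\mu z$. The maps
$$u\mapsto(j^Tu,\ \kappa j^Tu),\qquad (y,z)\mapsto G^{-1}jz$$
are mutually inverse isomorphisms between $\ker(1-F)$ and $\ker\Sigma$.

So $\Sigma$ has constant rank and induces a nondegenerate symmetric form on the bundle $\C^{2N}/\ker\Sigma$. This quotient is therefore isomorphic to $\eta\otimes\C$ for a real bundle $\eta$. Choose a real bundle $\eta'$ with $\eta\oplus\eta'$ trivial. Since $\ker\Sigma\oplus(\eta\otimes\C)$ is trivial, $\ker\Sigma$ is stably isomorphic to $\eta'\otimes\C$. \qed

\end{document}
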